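\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\skp}[2]{\langle #1,#2\rangle}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Campanato estimates for degenerate stochastic equations]
{Campanato estimates for the stochastic $p$-Laplace system and the
stochastic porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of the stochastic $p$-Laplace system have,
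almost surely, a locally H\"older continuous gradient. This holds for all
$p>\max\{1,\frac{2n}{n+2}\}$ and for nonlinear multiplicative noise whose
coefficient is only H\"older continuous. A small H\"older exponent of the
noise passes to $|\nabla u|^{(p-2)/2}\nabla u$ with an arbitrarily small
loss, and a loss is unavoidable for every $p$. As an application we obtain
H\"older continuity for the stochastic porous medium equation with nonlinear
multiplicative noise, including space-time white noise in one dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open and $\Omega_T=\Omega\times(0,T)$. This
article concerns the interior regularity of local weak solutions
$u:\Omega_T\to\R^N$ of the stochastic $p$-Laplace system
\begin{equation}\label{eq:spde}
  du-\dv A(\nabla u)\,dt=f(x,t,u)\,dt+\sum_{k\ge1}g_k(x,t,u)\,dW^k
  \qquad\text{in }\Omega_T .
\end{equation}
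Here the $W^k$ are independent Brownian motions, and we write
\[
  A(P)=|P|^{p-2}P,\qquad V(P)=|P|^{\frac{p-2}2}P .
\]
The coefficients may be random, and they are only measurable in time. They
grow at most linearly in $u$, and $g=(g_k)$ is locally $\alpha$-H\"older
continuous in $(x,u)$, see Assumption~\ref{ass:g}. No initial or boundary
values are prescribed.

System \eqref{eq:spde} and the stochastic porous medium equation are the two
basic examples of the variational theory of stochastic PDE, see
\cite{KR,LR,BDR}. Without noise the central regularity theorem is that of
DiBenedetto and Friedman \cite{DF,DiB}: for $p>\max\{1,\frac{2n}{n+2}\}$ the
gradient is H\"older continuous. Our main result is the stochastic
counterpart of this theorem.

\begin{theorem}\label{thm:main}
Let $p>\max\{1,\frac{2n}{n+2}\}$. There is $\beta_0=\beta_0(n,N,p)>0$ with
the following property. Let $f,g$ satisfy Assumption~\ref{ass:g} with
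exponent $\alpha$, and let $u$ be a local weak solution of \eqref{eq:spde}.
Then, almost surely, $\nabla u$ is locally H\"older continuous in
$\Omega_T$. More precisely, for $0<\beta<\min\{\alpha,\beta_0\}$ and every
compact subset of $\Omega_T$ there is a finite random constant $C$ such that
on this subset
\begin{equation}\label{eq:main}
  |V(\nabla u)(x,t)-V(\nabla u)(x',t')|
  \le C\big(|x-x'|+|t-t'|^{1/\zeta}\big)^\beta ,
\end{equation}
where $\zeta=2+\beta\max\{0,\frac4p-2\}$.
\end{theorem}

The dependence on the noise is optimal for every $p$. Estimate
\eqref{eq:main} can fail for $\beta=\alpha$, and for merely bounded $g$ the
gradient can be locally unbounded, see Proposition~\ref{pro:sharp}. For
$p<\frac{2n}{n+2}$ there are unbounded weak solutions even without noise
\cite{DiB}.

For linear equations a stochastic Schauder theory is available
\cite{Mik,DL}. H\"older estimates for uniformly parabolic quasilinear
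equations were proved in \cite{DDH,HWW,OW1,OW2}. For equations of
$p$-Laplace type the results known to us give Sobolev regularity and require
a differentiable noise coefficient. Gess \cite{Ge1} constructed strong
solutions. Breit \cite{Br} proved $\nabla V(\nabla u)\in L^2$ and, under
Uhlenbeck structure, $\nabla u\in L^q$ for all finite $q$. Wichmann
\cite{Wi} studied the regularity in time. If the noise is additive and
smooth in space, one can subtract the stochastic integral and argue
deterministically. This fails under Assumption~\ref{ass:g}, because the
stochastic integral need not have a gradient. To our knowledge, continuity
of $\nabla u$ for $p\neq2$ and nonlinear multiplicative noise was open even
for $N=1$.

The idea of the proof comes from the work of Diening, Kaplick\'y and
Schwarzacher on the generalized Stokes system \cite{DKS2}, see also
\cite{DKS1}. They never differentiate the equation with force. Instead they
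compare the solution on every ball with a solution of the homogeneous
problem, and use a decay estimate for the latter to pass the Campanato
regularity of the force to the nonlinear quantity which scales like the
force. For a force $\dv G$ this quantity is the stress. For a noise,
It\^o's formula shows that it is $V(\nabla u)$. Deterministic parabolic
versions of the comparison method, based on the intrinsic cylinders of
DiBenedetto, can be found in \cite{Mis,KM,Schw}.

The stochastic problem has an additional difficulty. The shape of an
intrinsic cylinder depends on the values of $\nabla u$ inside it. Its
initial time is therefore not a stopping time, and It\^o's formula cannot be
used on it. We overcome this by a comparison estimate which does not depend
on the shape of the cylinder and has an exponential tail. Up to a logarithm,
it then holds almost surely on all small cylinders of all shapes at once.
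After that the intrinsic geometry can be chosen path by path.

The last step is an abstract statement, Theorem~\ref{thm:transfer}, which
also applies to the stochastic porous medium equation
\begin{equation}\label{eq:pme}
  du-\Delta(|u|^{m-1}u)\,dt=f\,dt+\sum_{k\ge1}g_k\,dW^k,\qquad m>1 .
\end{equation}
For spatially smooth linear noise, \eqref{eq:pme} can be transformed into a
random PDE, and continuity is known \cite{BR,Ge2}. For nonlinear noise,
boundedness was proved in \cite{DG} and optimal Sobolev regularity in
\cite{BGW}. Solutions driven by space-time white noise were constructed in
\cite{DGG}. We are not aware of a proof of space-time continuity in these
nonlinear cases. In Sections~\ref{sec:pme} and~\ref{sec:rough} we prove
H\"older continuity for function-valued noise, for white noise if $n=1$, and
for noise with spatial correlation $|x-y|^{-a}$, $0<a<\min\{2,n\}$. The
solutions may change sign, and the noise coefficient need not be continuous.
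We do not treat regularity at the boundary, nor noise which depends on
$\nabla u$.

\section{Notation, definitions and auxiliary results}

\subsection{Notation}
A cylinder with center $z=(x,t)$, radius $r$ and half-height $d$ is a set
$Q=B_r(x)\times(t-d,t+d)$. We put
$\theta Q=B_{\theta r}(x)\times(t-\theta^2d,t+\theta^2d)$. The mean value
over a set $E$ is $\mean{F}_E$, the pairing in the space variable is
$\skp{\cdot}{\cdot}$, and
\[
  \|F\|_Q=\mean{|F|^2}_Q^{1/2}.
\]
Throughout, $p>\max\{1,\frac{2n}{n+2}\}$ and $p'=\frac p{p-1}$. We have
$|V(P)|^2=|P|^p$ and, see for example \cite{DE},
\begin{equation}\label{eq:hammer}
  (A(P)-A(P'))\cdot(P-P')\ge c\,|V(P)-V(P')|^2 .
\end{equation}
Let
\[
  s=2-\tfrac4p,\qquad \bar s=\max\{s,-\tfrac{ns}2\}.
\]
The restriction on $p$ gives $0\le\bar s<2$. For $\mu>0$ the
\emph{intrinsic cylinder} $Q^\mu_r(z)$ has center $z$, radius $r$ and
half-height $\mu^{-s}r^2$. We abbreviate $Q_r=Q^1_r(0)$. If $\kappa\ge1$
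and $\rho=r\min\{1,\kappa^{s/2}\}$, then
\begin{equation}\label{eq:geom}
  Q^{\kappa\mu}_\rho(z)\subset Q^\mu_r(z),\qquad
  |Q^{\kappa\mu}_\rho(z)|=\kappa^{-\bar s}\,|Q^\mu_r(z)| .
\end{equation}

\subsection{The noise and weak solutions}
We fix a filtered probability space satisfying the usual conditions, and
independent real Brownian motions $W^k$ with respect to its filtration. The
dependence on the sample point is not displayed. We write
$|g|^2=\sum_k|g_k|^2$.

\begin{assumption}\label{ass:g}
The random fields $f,g_k:\Omega\times[0,T]\times\R^N\to\R^N$ are
progressively measurable, jointly with $(x,v)$. There are $\alpha\in(0,1]$,
$K_0>0$ and, for each $M>0$, a constant $K_M$ such that
\begin{align*}
  |f(x,t,v)|+|g(x,t,v)|&\le K_0(1+|v|),\\
  |g(x,t,v)-g(x',t,v')|&\le K_M(|x-x'|+|v-v'|)^\alpha
  \qquad\text{if }|v|,|v'|\le M .
\end{align*}
\end{assumption}

Once $u$ is given, $f$ and $g$ stand for $f(x,t,u(x,t))$ and
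$g(x,t,u(x,t))$.

\begin{definition}
A progressively measurable process $u$ with paths in
$C([0,T];L^2_{\rm loc}(\Omega))\cap L^p(0,T;W^{1,p}_{\rm loc}(\Omega))$ is a
local weak solution of \eqref{eq:spde} if for every
$\xi\in C_0^\infty(\Omega;\R^N)$, almost surely, for all $t$,
\[
  \skp{u(t)-u(0)}{\xi}+\int_0^t\skp{A(\nabla u)}{\nabla\xi}\,dt'
  =\int_0^t\skp f\xi\,dt'+\sum_k\int_0^t\skp{g_k}\xi\,dW^k .
\]
\end{definition}

No moments and no uniqueness are assumed. In particular, martingale
solutions are included.

\subsection{Two probabilistic tools}
We use the following form of the existence theorem for monotone equations,
see \cite{KR} and \cite[Theorems 4.2.4 and 4.2.5]{LR}.

\begin{theorem}\label{thm:KR}
Let $E\subset\mathsf H\subset E^*$ be a Gelfand triple, with $E$ separable
and reflexive. For $t\in[t_0,t_1]$ let $\mathcal A(t):E\to E^*$,
$G_k(t)\in\mathsf H$ and $F(t)\ge0$ be progressively measurable. Assume that
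$-\mathcal A(t)$ is monotone and hemicontinuous, that
\[
  \skp{\mathcal Av}v\le-c\|v\|_E^p+F,\qquad
  \|\mathcal Av\|_{E^*}^{p'}\le C\|v\|_E^p+F ,
\]
and that $\int_{t_0}^{t_1}(F+\sum_k\|G_k\|_{\mathsf H}^2)\,dt$ has finite
expectation. Then $dw=\mathcal Aw\,dt+\sum_kG_k\,dW^k$, $w(t_0)=0$, has an
adapted solution with paths in $C([t_0,t_1];\mathsf H)\cap L^p(t_0,t_1;E)$,
and
\begin{equation}\label{eq:ito}
  d\|w\|_{\mathsf H}^2
  =\Big(2\skp{\mathcal Aw}w+\sum_k\|G_k\|_{\mathsf H}^2\Big)dt
  +2\sum_k(w,G_k)_{\mathsf H}\,dW^k .
\end{equation}
\end{theorem}

In our applications $\mathcal A$, $G_k$ and $F$ are built from $u,f,g$, and
the integral above is only finite almost surely. This is enough. We replace
$u,f,g$ by zero after the first time at which the running integral reaches
$j$, and apply the theorem. By monotonicity the solutions for different $j$
agree up to the smaller of the two stopping times. Almost surely no stopping
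occurs for large $j$.

The next lemma turns an energy inequality into a tail bound. A bound of this
kind underlies the stochastic De Giorgi iteration in \cite{HWW}.

\begin{lemma}\label{lem:tail}
Let $X,D,S,Z$ be continuous adapted processes on $[t_0,t_1]$ which vanish at
$t_0$. Let $X\ge0$, let $D$ and $S$ be non-decreasing, and let $Z$ be a
local martingale with quadratic variation $[Z]$. If
\[
  X+D\le S+Z\qquad\text{and}\qquad d[Z]\le4X\,dS,
\]
then for all $y>0$ and $L\ge2$
\[
  \PP\Big(S(t_1)\le y,\ \sup_t\,(X+D)>Ly\Big)\le e^{-L/32}.
\]
\end{lemma}

\begin{proof}
On this event let $t$ be the first time at which $X+D=Ly$. Then
$Z(t)\ge a:=Ly/2$ and $[Z](t)\le b:=4Ly^2$. So the supermartingale
$\exp(\frac abZ-\frac{a^2}{2b^2}[Z])$, which starts at $1$, reaches the level
$e^{a^2/(2b)}=e^{L/32}$. The maximal inequality gives the claim.
\end{proof}

\section{Proof of the main theorem}

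In this section $u$ is a local weak solution of \eqref{eq:spde}. The proof
has three ingredients: local boundedness of $u$, an approximation by
solutions of the deterministic homogeneous system, and a decay estimate for
these solutions. Probability is used only for the first two.

For a cylinder $Q=B\times I$ let $\HH(Q)$ be the set of all $V(\nabla h)$,
where $h\in C(I;L^2(B))\cap L^p(I;W^{1,p}(B))$ is a weak solution of
\begin{equation}\label{eq:hom}
  \partial_th-\dv A(\nabla h)=0\qquad\text{in }Q .
\end{equation}

\subsection{Local boundedness}
We run De Giorgi's iteration in probability, in the spirit of \cite{HWW}.

\begin{lemma}\label{lem:bounded}
Almost surely, $u\in L^\infty_{\rm loc}(\Omega_T)$.
\end{lemma}

\begin{proof}
Fix a cylinder $Q\Subset\Omega_T$. Constants may depend on $n,p,K_0$ and
$Q$. Put $\bar q=\max\{p,2\}$ and $q=p\frac{n+2}n$, so that $q>\bar q$. Let
$Q^{(j)}=(\frac12+2^{-j-1})Q$. Choose $\eta_j\in C_0^\infty(Q^{(j)})$ with
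$0\le\eta_j\le1$, $\eta_j=1$ on $Q^{(j+1)}$ and
$|\nabla\eta_j|+|\partial_t\eta_j|\le c2^j$. For $\lambda\ge2$ let
$\lambda_j=\lambda(1-2^{-j-1})$, and let $\lambda_j'<\lambda_j''$ divide
$[\lambda_j,\lambda_{j+1}]$ into three equal parts. Let $\chi_j$ be the
characteristic function of $Q^{(j)}\cap\{|u|>\lambda_j\}$, and put
\[
  Y_j=\iint\chi_j|u|^{\bar q}\,dx\,dt .
\]

Fix $j$ and write $\eta=\eta_j$. Take $\phi\in C^2([0,\infty))$ such that
$\phi=0$ on $[0,\lambda_j]$, $\phi''$ is non-decreasing, and $\phi''=1$ on
$[\lambda_j',\infty)$. Then $\phi'(a)\le a\phi''(a)\le a$ and
$(\phi')^2\le2\phi$. Hence the eigenvalues of the Hessian of
$v\mapsto\phi(|v|)$ lie between $\phi'(|v|)/|v|$ and $1$. We apply It\^o's
formula to
\[
  X(t)=\int\eta^p\phi(|u|)\,dx .
\]
This is justified by mollification in $x$, as the Hessian is bounded and
continuous. By Young's inequality the term containing $\nabla\eta$ is
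bounded by
\[
  p\,\eta^{p-1}|\nabla\eta|\,|\nabla u|^{p-1}\phi'(|u|)
  \le\tfrac12\eta^p\frac{\phi'(|u|)}{|u|}|\nabla u|^p+c2^{jp}\chi_j|u|^p .
\]
Since $\lambda_j\ge1$, the terms containing $\partial_t\eta$ and $f$, and
the It\^o correction, are bounded by $c2^j\chi_j|u|^2$. We obtain
$X+D\le S+Z$, where $Z$ is the stochastic integral and
\[
  D(t)=\frac12\int_0^t\!\!\int\eta^p\frac{\phi'(|u|)}{|u|}|\nabla u|^p,\qquad
  S(t)=c2^{jp}\int_0^t\!\!\int\chi_j|u|^{\bar q}.
\]
By the Cauchy--Schwarz inequality
$d[Z]\le2X\int\chi_j|g|^2dx\,dt\le4X\,dS$, if $c$ is large enough. Let
$L\ge2$ and $y_j>0$. By Lemma~\ref{lem:tail}, outside an event $E_j$ of
probability at most $e^{-(L+j)/32}$,
\begin{equation}\label{eq:DG}
  Y_j\le y_j\quad\Longrightarrow\quad\sup_t\,(X+D)\le c(L+j)2^{jp}y_j .
\end{equation}

Let $v=\eta^p(|u|-\lambda_j'')_+$. Where $|u|\ge\lambda_j''$ we have
$\phi'(|u|)\ge|u|-\lambda_j'\ge c2^{-j}|u|$. Therefore
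\[
  \int v^2dx\le2X,\qquad\iint|\nabla v|^p\le c2^jD(T)+c2^{jp}Y_j .
\]
Moreover, $v\ge c2^{-j}|u|$ where $\chi_{j+1}=1$. The parabolic embedding
\cite[Proposition I.3.1]{DiB} gives
\[
  Y_{j+1}\le c2^{jq}\lambda^{\bar q-q}\iint v^q
  \le c2^{jq}\lambda^{\bar q-q}\Big(\sup_t\int v^2dx\Big)^{\frac pn}
  \iint|\nabla v|^p .
\]
So there is $b=b(n,p)>1$ such that, outside $E_j$, the inequality
$Y_j\le y_j$ implies
\[
  Y_{j+1}\le c\,b^j\lambda^{\bar q-q}(Ly_j)^{1+\frac pn}.
\]
We choose $y_j=Lb^{-jn/p}$. Then the right-hand side equals
$c\lambda^{\bar q-q}L^{1+2p/n}y_j$. This is at most $y_{j+1}$ if
$\lambda=\lambda(L)$ is large. Consequently $Y_j\to0$, and thus
$|u|\le\lambda$ on $\frac12Q$, outside an event of probability at most
\[
  \PP\Big(\iint_Q|u|^{\bar q}>L\Big)+\sum_{j\ge0}e^{-(L+j)/32}.
\]
This tends to zero as $L\to\infty$.
\end{proof}

\subsection{Approximation by the homogeneous system}
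From now on $Q_*\Subset\Omega_T$ is a fixed cylinder whose radius and
half-height are at most $1$.

\begin{definition}\label{def:approx}
Let $a>0$. A function $U\in L^2(Q_*)$ has the approximation property of
order $a$ if for every $L\ge1$ there is $r_L>0$ such that the following
holds. For every cylinder $Q\subset Q_*$ with radius $r\le r_L$ and
half-height $d\ge r^L$ there is $H\in\HH(\frac18Q)$ with
\[
  \|U-H\|_{\frac18Q}\le r^a\,(1+\|U\|_Q).
\]
\end{definition}

\begin{lemma}\label{lem:approx}
Almost surely, $U=V(\nabla u)$ has the approximation property of every order
$a<\min\{\alpha,\frac12\}$.
\end{lemma}

\begin{proof}
On bounded sets a H\"older exponent can be decreased. So we may assume
$\alpha\le\frac12$.

\emph{Step 1: one cylinder.} Let $Q=B\times(t_0,t_1)\subset Q_*$ be a
deterministic cylinder of radius $r$, and let $\tilde g=g-\mean g_B$, where
the mean is taken at fixed time. We solve
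\begin{equation}\label{eq:w}
  dw=\dv\big(A(\nabla u)-A(\nabla u-\nabla w)\big)dt+f\,dt
  +\sum_k\tilde g_k\,dW^k,\qquad w(t_0)=0,
\end{equation}
with $E=W^{1,p}_0(B)$ and $\mathsf H=L^2(B)$. Theorem~\ref{thm:KR} applies
with $F=c\int_B(|\nabla u|^p+|f|^{p'})\,dx$, which is almost surely
integrable by Lemma~\ref{lem:bounded}. Put
\[
  h=u-w-\sum_k\int_{t_0}^t\mean{g_k}_B\,dW^k .
\]
The last term does not depend on $x$, so $\nabla h=\nabla u-\nabla w$. In
the equation for $h$ all stochastic integrals cancel. Using a countable
dense set of test functions, we see that almost every path of $h$ solves
\eqref{eq:hom}. Thus $H_Q:=V(\nabla h)\in\HH(Q)$ almost surely.

By \eqref{eq:hammer},
\[
  \mathcal E:=\int_B(A(\nabla u)-A(\nabla h))\cdot\nabla w\,dx
  \ge c\int_B|U-H_Q|^2dx .
\]
Also $|\nabla w|^p\le c|U-H_Q|^2+c|U|^2$. The inequalities of Poincar\'e and
Young, together with $r\le1$, give
\[
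  2|\skp fw|\le cr\|f\|_{L^{p'}(B)}\|\nabla w\|_{L^p(B)}
  \le\mathcal E+cr\int_B(|f|^{p'}+|U|^2)\,dx .
\]
By \eqref{eq:ito} the assumptions of Lemma~\ref{lem:tail} hold with
$X=\|w\|_{L^2(B)}^2$ and
\[
  D(t)=\int_{t_0}^t\mathcal E,\qquad
  S(t)=\int_{t_0}^t\!\int_B\big(|\tilde g|^2+cr|f|^{p'}+cr|U|^2\big).
\]
With $D_Q=D(t_1)$ and $S_Q=S(t_1)$ we get, for $y>0$ and $L\ge2$,
\begin{equation}\label{eq:tail}
  \PP(S_Q\le y,\ D_Q>Ly)\le e^{-L/32},\qquad
  \iint_Q|U-H_Q|^2\le cD_Q .
\end{equation}
Neither estimate depends on the shape of $Q$.

Let $M=1+\|u\|_{L^\infty(Q_*)}$. Since $2\alpha\le1$, the inequalities of
Jensen and Poincar\'e show for almost every $t$ that
\begin{align*}
  \mean{|\tilde g|^2}_B
  &\le\frac{K_M^2}{|B|^2}\int_B\int_B(2r+|u(x)-u(x')|)^{2\alpha}dx\,dx'\\
  &\le cK_M^2r^{2\alpha}(1+\mean{|\nabla u|}_B)^{2\alpha}
  \le cK_M^2r^{2\alpha}\mean{1+|U|^2}_B .
\end{align*}
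Hence there is a finite random constant $K\ge1$, independent of $Q$, with
\begin{equation}\label{eq:SQ}
  S_Q\le y_Q:=Kr^{2\alpha}\iint_Q(1+|U|^2).
\end{equation}

\emph{Step 2: countably many cylinders.} For integers $i,j\ge1$ let
$\mathcal D_{ij}$ be the set of cylinders in $Q_*$ with radius $2^{-i}$,
half-height $2^{-j}$ and center in
$\frac{2^{-i}}n\mathbb Z^n\times2^{-j}\mathbb Z$. It has at most
$c2^{ni+j}$ elements. For $Q\in\mathcal D_{ij}$ and $l\in\mathbb Z$ we use
\eqref{eq:tail} with $y=2^l$ and $L=32(n+1)(i+j+|l|)$. The sum of all these
probabilities is at most
\[
  c\sum_{i,j,l}2^{ni+j}e^{-(n+1)(i+j+|l|)}<\infty .
\]
By the Borel--Cantelli lemma there is, almost surely, an $i_0$ such that for
all $i\ge i_0$, all $j,l$ and all $Q\in\mathcal D_{ij}$
\[
  S_Q\le2^l\quad\Longrightarrow\quad D_Q\le32(n+1)(i+j+|l|)\,2^l .
\]
Fix such a sample point, outside the countably many null sets of Step~1.
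Constants $C$ may depend on it. We take $l=\lceil\log_2y_Q\rceil$. From
$c2^{-(n+1)i-j}\le y_Q\le C$ we get $|l|\le C(i+j)$. Therefore
\begin{equation}\label{eq:dyadic}
  \|U-H_Q\|_Q^2\le C(i+j)\,2^{-2\alpha i}\,(1+\|U\|_Q^2)
  \qquad\text{for }Q\in\mathcal D_{ij},\ i\ge i_0 .
\end{equation}

\emph{Step 3: all cylinders.} Let $Q\subset Q_*$ have radius $r$ and
half-height $d\ge r^L$. Choose $i,j$ with $\frac r4<2^{-i}\le\frac r2$ and
$\frac d4<2^{-j}\le\frac d2$. There is a lattice point within $2^{-i-1}$ in
space and $2^{-j-1}$ in time of the center of $Q$. The corresponding
$Q'\in\mathcal D_{ij}$ satisfies $\frac18Q\subset Q'\subset Q$. For small
$r$ we have $i\ge i_0$ and $i+j\le cL\log\frac1r$. Then \eqref{eq:dyadic}
yields
\[
  \|U-H_{Q'}\|_{\frac18Q}
  \le C\big(L\log\tfrac1r\big)^{1/2}r^\alpha(1+\|U\|_Q).
\]
For $a<\alpha$ and small $r$ this is at most $r^a(1+\|U\|_Q)$.
\end{proof}

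\subsection{Decay estimate for the homogeneous system}
The theorem of DiBenedetto and Friedman, see \cite{DF} and
\cite[Chapters VIII and IX]{DiB}, states the following. If $h$ solves
\eqref{eq:hom} in $Q_1$, then $\nabla h$ is bounded and H\"older continuous
in $Q_{3/4}$. The exponent and the norm are controlled by $n,N,p$ and an
upper bound for $\|\nabla h\|_{L^p(Q_1)}$. We need the following well-known
consequence.

\begin{theorem}\label{thm:decay}
For every $\Lambda\ge1$ there are $\gamma_\Lambda,\eps_\Lambda\in(0,1)$ and
$c_\Lambda\ge1$ such that the following holds for $Q=Q^\mu_r(z)$,
$H\in\HH(Q)$ and $\theta\in(0,\frac12]$.
\begin{itemize}
\item[(D1)] If $\|H\|_Q\le\Lambda\mu$, then $H$ is continuous in $\frac12Q$
and
\[
  |H(z)|+\theta^{-\gamma_\Lambda}\sup_{\theta Q}|H-H(z)|\le c_\Lambda\mu .
\]
\item[(D2)] If $P$ is a constant with $\mu/\Lambda\le|P|\le\Lambda\mu$ and
$\|H-P\|_Q\le\eps_\Lambda\mu$, then
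\[
  |H(z)-P|+\theta^{-1}\sup_{\theta Q}|H-H(z)|\le c_\Lambda\|H-P\|_Q .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Let $H=V(\nabla h)$, $z=(x,t)$ and $\lambda=\mu^{2/p}$, so that
$\lambda^{2-p}=\mu^{-s}$. The function
$(\lambda r)^{-1}h(x+r\,\cdot,t+\lambda^{2-p}r^2\,\cdot)$ solves
\eqref{eq:hom} in $Q_1$. So we may assume $Q=Q_1$ and $\mu=1$. Now (D1)
follows from the quoted theorem, since $V$ is locally H\"older continuous.

In (D2) we have $\|H\|_Q\le\Lambda+1$. So the H\"older norms of $\nabla h$
and $H$ in $Q_{3/4}$ are bounded in terms of $\Lambda$. By interpolation,
$\sup_{Q_{3/4}}|H-P|$ is as small as we wish if $\eps_\Lambda$ is small.
With $P=V(P')$ we may thus assume that $|\nabla h-P'|\le\frac12|P'|$ in
$Q_{3/4}$. On this ball of matrices $V$ is bi-Lipschitz, $A$ is smooth and
$DA$ is positive definite, with bounds depending on $\Lambda$. Difference
quotients show that each column $v$ of $\nabla h-P'$ is a local weak
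solution of
\[
  \partial_tv-\dv(DA(\nabla h)\nabla v)=0\qquad\text{in }Q_{3/4}.
\]
This is a uniformly parabolic linear system with H\"older continuous
coefficients. By Schauder theory \cite{Schl}, the supremum of $v$ in
$Q_{1/2}$ and its Lipschitz constant there with respect to
$|x|+|t|^{1/2}$ are at most $c\|v\|_{Q_{3/4}}$. This gives (D2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We deduce the main theorem from the following deterministic result. It does
not refer to any equation.

\begin{theorem}\label{thm:transfer}
Let $\HH(Q)\subset L^2(Q)$ be any sets of functions, with values in a fixed
Euclidean space, which satisfy {\rm(D1)} and {\rm(D2)}. There is
$\beta_0\in(0,\frac12)$, depending only on $n$ and the constants in
{\rm(D1)}, such that the following holds. If $U\in L^2(Q_*)$ has the
approximation property of order $a$ and $0<\beta<\min\{a,\beta_0\}$, then a
representative of $U$ satisfies
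\[
  |U(x,t)-U(x',t')|\le C\big(|x-x'|+|t-t'|^{1/\zeta}\big)^\beta
  \qquad\text{in }\tfrac12Q_*
\]
for some $C<\infty$, where $\zeta=2+\beta\max\{0,-s\}$.
\end{theorem}

\begin{proof}
\emph{Step 1: constants.} Let $\Lambda_1=8^{(n+2)/2}+1$,
$\gamma=\gamma_{\Lambda_1}$ and $c_1=8c_{\Lambda_1}$. Choose
$\tau_0\le\frac1{32}$ with $c_1(2\tau_0)^\gamma\le\frac18$, and define
$\beta_0$ by $\tau_0^{\beta_0}=\frac12$. Given $\beta<\beta_0$, define
$\tau<\tau_0$ by $\tau^\beta=\frac12$. Let $\Lambda_2=8c_1$ and
$c_2=8\Lambda_1c_{\Lambda_2}$. Choose, in this order,
$\vartheta,\eps,\theta_0\in(0,\frac1{16}]$ with
\begin{equation}\label{eq:const}
  c_2\vartheta\le\tfrac12\vartheta^\beta,\qquad
  \Lambda_1\eps\le\eps_{\Lambda_2},\qquad
  \frac{c_2\eps}{1-\vartheta^\beta}\le\frac18,\qquad
  c_1\theta_0^\gamma\le\frac\eps2 .
\end{equation}
Finally, $\delta\in(0,\eps]$ is a small number which depends only on these
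quantities and on $n,p$. The same dependence is allowed for the constants
$c$ below.

\emph{Step 2: the initial cylinder.} For small $R\in(0,1)$ put
\[
  b=\frac{n+3}{2-\bar s},\quad \mu_0=R^{-b},\quad
  r_0=R\min\{1,\mu_0^{s/2}\},\quad
  \mu_j=2^{-j}\mu_0,\quad r_j=\tau^jr_0 .
\]
The number $M=\mu_jr_j^{-\beta}\ge1$ does not depend on $j$. Let
$z\in\frac12Q_*$. In Steps 2--4 all cylinders are centered at $z$, and the
conditions on $R$ do not depend on $z$. If $R$ is small, then
\eqref{eq:geom} gives $Q^{\mu_0}_{r_0}\subset Q^1_R\subset Q_*$ and
\begin{equation}\label{eq:start}
  \|U\|_{Q^{\mu_0}_{r_0}}^2
  \le cR^{-n-2}\mu_0^{\bar s}\iint_{Q_*}|U|^2
  =cR\,\mu_0^2\iint_{Q_*}|U|^2\le\mu_0^2 .
\end{equation}
Since $s<2$, we have
$Q^{\mu_{j+1}}_{r_{j+1}}\subset Q^{\mu_j}_{2\tau r_j}\subset
Q^{\mu_j}_{r_j}$.

Let $\rho\le r_j$. Then $\rho\le\mu_j\le\rho^{-b}$. So the half-height of
$Q^{\mu_j}_\rho$ is at least $\rho^L$ with $L=2+|s|(b+1)$. We require
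$R\le r_L$, with $r_L$ from Definition~\ref{def:approx}, and
$4c_1R^{a-\beta}\le\delta$. Note that
$1+3c_1\mu_j\le4c_1\mu_jr_j^{-\beta}$. Hence, whenever $\rho\le r_j$ and
$\|U\|_{Q^{\mu_j}_\rho}\le3c_1\mu_j$, there is
$H\in\HH(Q^{\mu_j}_{\rho/8})$ with
\begin{equation}\label{eq:err}
  \|U-H\|_{Q^{\mu_j}_{\rho/8}}\le\delta\,(\rho/r_j)^\beta\mu_j .
\end{equation}

\emph{Step 3: an alternative.} Suppose that
\begin{equation}\label{eq:sub}
  \|U\|_{Q^{\mu_j}_{r_j}}\le\mu_j .
\end{equation}
By \eqref{eq:start} this holds for $j=0$. Write $r=r_j$ and $\mu=\mu_j$, and
take $H$ from \eqref{eq:err} with $\rho=r$. Then
$\|H\|_{Q^\mu_{r/8}}\le\Lambda_1\mu$. By (D1) the value $P=H(z)$ satisfies
$|P|\le c_1\mu$. Moreover, for $\theta\le\frac1{16}$ and every cylinder
$Q'\subset Q^\mu_{\theta r}$,
\begin{equation}\label{eq:one}
  \|U-P\|_{Q'}\le
  \Big(c_1\theta^\gamma+\delta\,\big(|Q^\mu_r|/|Q'|\big)^{1/2}\Big)\mu .
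\end{equation}
If $|P|\le\mu/4$, we take $\theta=2\tau$ and $Q'=Q^{\mu_{j+1}}_{r_{j+1}}$.
For small $\delta$ the right-hand side of \eqref{eq:one} is at most $\mu/4$.
Thus \eqref{eq:sub} holds for $j+1$, and we repeat the step. If $|P|>\mu/4$,
we stop and put $J(z)=j$. If we never stop, we put $J(z)=\infty$ and
$U^*(z)=0$.

\emph{Step 4: the non-degenerate case.} Let $J=J(z)<\infty$, $r=r_J$,
$\mu=\mu_J$ and $\rho_i=\vartheta^i\theta_0r$. Starting from $P_0=P$ we
construct constants $P_i$ with
\begin{equation}\label{eq:ind}
  \|U-P_i\|_{Q^\mu_{\rho_i}}\le\eps\vartheta^{i\beta}\mu,\qquad
  |P_{i+1}-P_i|\le c_2\eps\vartheta^{i\beta}\mu .
\end{equation}
For $i=0$ the first inequality follows from \eqref{eq:one} and
\eqref{eq:const}, if $\delta$ is small. Suppose that $P_0,\dots,P_i$ have
been found. By \eqref{eq:const} we have $|P_i-P_0|\le\mu/8$. Hence
$\mu/8\le|P_i|\le2c_1\mu$ and $\|U\|_{Q^\mu_{\rho_i}}\le3c_1\mu$. Take $H$
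from \eqref{eq:err} with $\rho=\rho_i$. Then
\[
  \|H-P_i\|_{Q^\mu_{\rho_i/8}}\le\Lambda_1\eps\vartheta^{i\beta}\mu
  \le\eps_{\Lambda_2}\mu .
\]
So (D2) applies. For $P_{i+1}=H(z)$ it gives the second inequality in
\eqref{eq:ind}. Together with \eqref{eq:err} it also gives, for small
$\delta$,
\[
  \|U-P_{i+1}\|_{Q^\mu_{\rho_{i+1}}}
  \le\big(c_2\vartheta\eps+\vartheta^{-\frac{n+2}2}\delta\big)
  \vartheta^{i\beta}\mu\le\eps\vartheta^{(i+1)\beta}\mu .
\]
This completes the induction. The limit $U^*(z)=\lim_iP_i$ satisfies
\begin{equation}\label{eq:nondeg}
  \frac{\mu_J}8\le|U^*(z)|\le2c_1\mu_J,\qquad
  \|U-U^*(z)\|_{Q^{\mu_J}_\rho(z)}\le cM\rho^\beta
  \quad\text{for }\rho\le r_J .
\end{equation}
For $\rho\le\rho_0$ the last estimate follows from \eqref{eq:ind}, and for
$\rho_0<\rho\le r_J$ from \eqref{eq:sub}.

\emph{Step 5: the Campanato estimate.} Put $\nu_j(z)=\mu_{\min\{j,J(z)\}}$
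and $C_j(z)=Q^{\nu_j(z)}_{r_j}(z)$. By \eqref{eq:sub} and \eqref{eq:nondeg},
for all $z\in\frac12Q_*$ and all $j$,
\begin{equation}\label{eq:camp}
  \|U-U^*(z)\|_{C_j(z)}\le c\mu_j=cMr_j^\beta,\qquad
  |U^*(z)|\le2c_1\nu_j(z).
\end{equation}
The radius and the half-height of $C_j(z)$ tend to zero, because $s\beta<2$.
As $U\in L^2$, the strong differentiation theorem \cite{JMZ} shows that
$\mean U_{C_j(z)}\to U(z)$ for almost every $z$. Hence $U^*=U$ almost
everywhere.

\emph{Step 6: H\"older continuity.} The half-height of every $C_j(z)$ is at
least $d_j=r_j^2\min\{\mu_0^{-s},\mu_j^{-s}\}$. Let $z=(x,t)$ and
$z'=(x',t')$ be points of $\frac12Q_*$ with $|x-x'|\le r_j/2$ and
$|t-t'|\le d_j/2$. We claim that
\begin{equation}\label{eq:claim}
  |U^*(z)-U^*(z')|\le c\mu_j .
\end{equation}
We may assume $\nu:=\nu_j(z)\ge\nu':=\nu_j(z')$. If $\nu=\mu_j$, the claim
follows from the second estimate in \eqref{eq:camp}. Otherwise $J(z)<j$ and
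$\nu=\mu_{J(z)}$. Put $\kappa=\nu/\nu'$,
$\rho=\frac12r_j\min\{1,\kappa^{s/2}\}$ and $Q'=Q^\nu_\rho(z)$. By
\eqref{eq:geom},
\[
  Q'\subset Q^{\nu'}_{r_j/2}(z)\subset C_j(z'),\qquad
  |Q'|=2^{-n-2}\kappa^{-\bar s}|C_j(z')| .
\]
We use \eqref{eq:nondeg} at $z$ and \eqref{eq:camp} at $z'$, and obtain
\[
  |U^*(z)-U^*(z')|\le\|U-U^*(z)\|_{Q'}+\|U-U^*(z')\|_{Q'}
  \le c\kappa^{\bar s/2}\mu_j .
\]
Since $\mu_j\le\nu'$ and $|U^*(z')|\le2c_1\nu'$, it follows that
$\nu/8\le|U^*(z)|\le c\kappa^{\bar s/2}\nu'$. This means
$\kappa\le c\kappa^{\bar s/2}$. As $\bar s<2$, we get $\kappa\le c$, which
proves \eqref{eq:claim}.

Finally, $\mu_j=Mr_j^\beta$, the quotient $d_j/r_j^\zeta$ does not depend on
$j$, and $|U^*|\le2c_1\mu_0$. So \eqref{eq:claim} implies the asserted
estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:decay} the sets $\HH(Q)$ satisfy (D1) and (D2), with
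constants depending on $n,N,p$. Take $\beta_0<\frac12$ from
Theorem~\ref{thm:transfer}. Given $\beta<\min\{\alpha,\beta_0\}$, choose $a$
with $\beta<a<\min\{\alpha,\frac12\}$. Lemma~\ref{lem:approx} and
Theorem~\ref{thm:transfer} give \eqref{eq:main} in $\frac12Q_*$, outside a
null set which does not depend on $\beta$. Countably many cylinders
$\frac12Q_*$ cover $\Omega_T$. Since $V^{-1}$ is locally H\"older
continuous, so is $\nabla u$.
\end{proof}

In the deterministic estimates of \cite{DKS2} the exponent of the force is
attained. The next result shows that the exponent of the noise is not.

\begin{proposition}\label{pro:sharp}
Let $N=1$, $0\in\Omega$ and $0\le\alpha<1$. Let $u$ be a local weak solution
of
\[
  du-\dv A(\nabla u)\,dt=g\,dW,\qquad
  g(x)=\operatorname{sign}(x_1)|x_1|^\alpha ,
\]
with a single Brownian motion $W$. Almost surely the following holds on
every cylinder $B_R(0)\times I\subset\Omega_T$. If $\alpha=0$, then
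$\nabla u$ is not bounded. If $\alpha>0$, then $V(\nabla u)$ has no
continuous representative which is $\alpha$-H\"older continuous in $x$,
uniformly in $t$.
\end{proposition}

\begin{proof}
Since $g$ is not affine on $B_1$, there is $\xi\in C_0^\infty(B_1)$ which is
orthogonal to all affine functions and satisfies $\skp g\xi=1$. Put
$\xi_r=r^{-n}\xi(\cdot/r)$. Almost surely, for all small $r$ and all $t<t'$,
\begin{equation}\label{eq:W}
  r^\alpha(W(t')-W(t))=\skp{u(t')-u(t)}{\xi_r}
  +\int_t^{t'}\skp{A(\nabla u)}{\nabla\xi_r}.
\end{equation}
Suppose that the assertion fails on some cylinder. We claim that there are
$a_1,a_2\ge0$ with $a_1+a_2=2\alpha$ such that, on a subinterval of $I$ and
for small $r$,
\[
  |\skp u{\xi_r}|\le Cr^{1+a_1},\qquad
  |\skp{A(\nabla u)}{\nabla\xi_r}|\le Cr^{a_2-1}.
\]
For $\alpha=0$ this holds with $a_1=a_2=0$. Let $\alpha>0$. If
$\nabla u(0,t)\ne0$ for some $t\in I$, then $\nabla u$ and $A(\nabla u)$ are
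$\alpha$-H\"older continuous in $x$ near $(0,t)$, and we take
$a_1=a_2=\alpha$. Otherwise $|\nabla u|\le C|x|^{2\alpha/p}$, and we take
$a_1=2\alpha/p$ and $a_2=2\alpha/p'$.

We have $2+a_1-a_2>0$. For small $t'-t$ we define $r$ by
$t'-t=r^{2+a_1-a_2}$. Then \eqref{eq:W} gives
\[
  |W(t')-W(t)|\le Cr^{1+a_1-\alpha}=C\,|t'-t|^{1/2}.
\]
By L\'evy's theorem on the modulus of continuity, almost surely there is no
interval on which $W$ satisfies such a bound.
\end{proof}

\section{An application to the stochastic porous medium equation}
\label{sec:pme}

We now consider \eqref{eq:pme} for a real-valued $u$. We put $p=m+1>2$, so
that $A(u)=|u|^{m-1}u$ and $V(u)=|u|^{(m-1)/2}u$. For a ball $B$ let
$\Delta_B$ be the Dirichlet Laplacian. The space $H^{-1}(B)$ carries the
norm $\skp{-\Delta_B^{-1}v}v^{1/2}$.

Let $u$, $f$ and $g_k$ be progressively measurable, where the $g_k$ take
values in $H^{-1}_{\rm loc}(\Omega)$. We call $u$ a \emph{local solution} of
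\eqref{eq:pme} if its paths belong to $L^p(0,T;L^p_{\rm loc}(\Omega))$ and
for every $\xi\in C_0^\infty(\Omega_T)$, almost surely,
\[
  \iint\big(u\,\partial_t\xi+A(u)\Delta\xi+f\xi\big)dx\,dt
  +\sum_k\int_0^T\skp{g_k}\xi\,dW^k=0 .
\]
The data may depend on $u$ in any way which is compatible with the bounds
\begin{equation}\label{eq:noise}
  |f|\le K(1+|u|^m),\qquad
  \sum_k\|g_k\|_{H^{-1}(B)}^2\le Kr^{2\alpha}\int_B(1+|u|^{m+1})\,dx .
\end{equation}
These are required almost surely, for almost all $t$, and for all balls
$B\Subset\Omega$ of radius $r\le1$.

\begin{theorem}\label{thm:pme}
Let $m>1$. There is $\beta_0=\beta_0(n,m)>0$ such that the following holds.
Let $u$ be a local solution of \eqref{eq:pme}, and let \eqref{eq:noise} hold
for some $\alpha>0$. Then, almost surely, $|u|^{(m-1)/2}u$ is locally
$\beta$-H\"older continuous in $\Omega_T$ with respect to $|x|+|t|^{1/2}$,
for every $\beta<\min\{\alpha,\beta_0\}$. In particular, $u$ is locally
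H\"older continuous.
\end{theorem}

In this section $\HH(Q)$ denotes the set of all $V(h)$, where $h\in L^p(Q)$
solves
\begin{equation}\label{eq:pmehom}
  \partial_th=\Delta A(h)
\end{equation}
in the sense of distributions. We use the following classical result. Let
$h$ be a bounded, possibly sign-changing solution of \eqref{eq:pmehom} in
$Q_{7/8}$ with $\nabla A(h)\in L^2$. Then $h$ is H\"older continuous in
$Q_{3/4}$. The exponent and the norm are controlled by $n,m$ and an upper
bound for $\|h\|_{L^p(Q_{7/8})}$. See \cite{And} for the supremum estimate,
which is applied to the subsolutions $h_\pm$, and \cite{DF,Liao} for the
H\"older estimate. We have to extend this to distributional solutions.

\begin{lemma}\label{lem:pmedecay}
The sets $\HH(Q)$ satisfy {\rm(D1)} and {\rm(D2)}, with constants depending
only on $n,m$ and $\Lambda$.
\end{lemma}

\begin{proof}
With $\lambda=\mu^{2/p}$ we pass to
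$\lambda^{-1}h(x+r\,\cdot,t+\lambda^{2-p}r^2\,\cdot)$. So we may assume
$Q=Q_1$ and $\mu=1$. For a suitable $t_1$ we have $h(t_1)\in L^p(B_1)$ and
$h(t)=h(t_1)+\Delta\int_{t_1}^tA(h)$ for almost every $t$. The function
\[
  y(t)=\Delta_{B_1}^{-1}h(t_1)+\int_{t_1}^tA(h)
\]
belongs to $L^\infty(-1,1;L^{p'}(B_1))$. It satisfies $\Delta y=h$ and
$\partial_ty=A(h)$. By elliptic regularity
$y\in L^p(-1,1;W^{2,p}_{\rm loc}(B_1))$.

Let $\eta\in C_0^\infty(Q_1)$ be equal to $1$ on $Q_{15/16}$, and put
\[
  \tilde y=\eta y,\qquad\tilde h=\Delta\tilde y,\qquad
  e=A(\tilde h)-\partial_t\tilde y\in L^{p'}(Q_1).
\]
On $Q_{15/16}$ we have $\tilde h=h$ and $e=0$. Choose
$e_j\in C_0^\infty(Q_1)$ which vanish on $Q_{7/8}$ and converge to $e$ in
$L^{p'}$. Let $h_j$ be the bounded energy solution of
$\partial_th_j=\Delta A(h_j)-\Delta e_j$ in $Q_1$ with zero initial and
boundary values, see \cite[Chapter 5]{Vaz}. Then $y_j=\Delta_{B_1}^{-1}h_j$
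satisfies $\partial_ty_j=A(h_j)-e_j$. We multiply the equation for
$\tilde y-y_j$ by $\Delta(\tilde y-y_j)=\tilde h-h_j$ and integrate. The
time derivative contributes
$-\frac12\|\nabla(\tilde y-y_j)(1)\|_{L^2}^2\le0$. Since $p>2$, we get
\[
  c\iint|\tilde h-h_j|^p
  \le\iint(A(\tilde h)-A(h_j))(\tilde h-h_j)
  \le\iint(e-e_j)(\tilde h-h_j).
\]
Thus $h_j\to h$ in $L^p(Q_{7/8})$. The quoted estimate for $h_j$ passes to
the limit, which gives (D1). Caccioppoli's inequality for $h_j$ shows in
addition that $\nabla A(h)\in L^2_{\rm loc}(Q_{3/4})$.

For (D2) write $P=V(P')$. As in the proof of Theorem~\ref{thm:decay} we may
assume $|h-P'|\le\frac12|P'|$ in $Q_{3/4}$. There $v=h-P'$ is a local weak
solution of $\partial_tv=\dv(m|h|^{m-1}\nabla v)$. This equation is
uniformly parabolic with a H\"older continuous coefficient, and Schauder
theory gives (D2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pme}]
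We may assume $\alpha\le\frac12$. Let $U=V(u)$, and let
$Q=B\times(t_0,t_1)\subset Q_*$ be a deterministic cylinder of radius $r$.
We apply Theorem~\ref{thm:KR} with $E=L^p(B)$, $\mathsf H=H^{-1}(B)$,
$G_k=g_k$ and
\[
  \skp{\mathcal Aw}v=-\int_B\big(A(u)-A(u-w)+\Delta_B^{-1}f\big)\,v\,dx .
\]
We can take $F=c\int_B(1+|u|^p)\,dx$. Testing with $v=-\Delta\xi$ for
$\xi\in C_0^\infty(B)$ shows that the solution satisfies
\[
  dw=\Delta\big(A(u)-A(u-w)\big)dt+f\,dt+\sum_kg_k\,dW^k
\]
in the sense of distributions. Hence almost every path of $h=u-w$ solves
\eqref{eq:pmehom}, and $H_Q:=V(h)\in\HH(Q)$.

Put $\mathcal E=\int_B(A(u)-A(h))\,w\,dx$. It dominates both
$c\int_B|U-H_Q|^2dx$ and $c\int_B|w|^pdx$. Therefore
\[
  2\Big|\int_Bw\,\Delta_B^{-1}f\,dx\Big|
  \le cr^2\|f\|_{L^{p'}(B)}\|w\|_{L^p(B)}
  \le\mathcal E+cr^2\int_B|f|^{p'}dx .
\]
By \eqref{eq:ito} we can use Lemma~\ref{lem:tail} with
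$X=\|w\|_{H^{-1}(B)}^2$, $D(t)=\int_{t_0}^t\mathcal E$ and
\[
  S(t)=\int_{t_0}^t\Big(\sum_k\|g_k\|_{H^{-1}(B)}^2
  +cr^2\int_B|f|^{p'}dx\Big).
\]
This gives \eqref{eq:tail}. Since $mp'=m+1$ and $|U|^2=|u|^{m+1}$,
assumption \eqref{eq:noise} gives \eqref{eq:SQ}. Steps 2 and 3 in the proof
of Lemma~\ref{lem:approx} use only these two estimates. So, almost surely,
$U$ has the approximation property of every order $a<\alpha$. The claim now
follows from Lemma~\ref{lem:pmedecay} and Theorem~\ref{thm:transfer}.
\end{proof}

\section{An application to white and coloured noise}
\label{sec:rough}

We verify \eqref{eq:noise} for the usual types of noise. Let $\dot W$ be a
Gaussian noise which is white in time and has the spatial covariance form
$\Gamma$. Let $(e_k)$ be an orthonormal basis of the Hilbert space with
scalar product $\Gamma$. For a progressively measurable field $\sigma$, such
as $\sigma(x,t,u(x,t))$, the It\^o product $\sigma\dot W$ corresponds to
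$\skp{g_k}\xi=\Gamma(\sigma\xi,e_k)$.

\begin{corollary}
Let $m>1$, and let $u$ be a local solution of \eqref{eq:pme} with
$|f|\le K(1+|u|^m)$. Then $u$ is almost surely locally H\"older continuous
in $\Omega_T$ in each of the following cases.
\begin{itemize}
\item[(a)] The $g_k$ are functions and $\sum_k|g_k|^2\le K(1+|u|^{m+1})$.
\item[(b)] The noise is $\sigma\dot W$ with $\sigma^2\le K(1+|u|^{m+1})$,
$n=1$, and $\dot W$ is space-time white noise.
\item[(c)] The noise is $\sigma\dot W$ with $\sigma^2\le K(1+|u|^{m+1})$,
and for some $0<a<\min\{2,n\}$
\[
  \Gamma(\phi,\psi)=\iint\phi(x)\psi(y)\,|x-y|^{-a}\,dx\,dy .
\]
\end{itemize}
\end{corollary}

\begin{proof}
In case (a) we have $\|g_k\|_{H^{-1}(B)}\le cr\|g_k\|_{L^2(B)}$. So
\eqref{eq:noise} holds with $\alpha=1$.

For the other cases let $\varphi_l$ be an orthonormal basis of $L^2(B)$ with
$-\Delta_B\varphi_l=\lambda_l\varphi_l$. Parseval's identity gives
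\[
  \Sigma:=\sum_k\|g_k\|_{H^{-1}(B)}^2
  =\sum_l\lambda_l^{-1}\Gamma(\sigma\varphi_l,\sigma\varphi_l)
  =\int_0^\infty\sum_le^{-\lambda_l\tau}\,
  \Gamma(\sigma\varphi_l,\sigma\varphi_l)\,d\tau .
\]
For $\tau>0$ the series $\sum_le^{-\lambda_l\tau}\varphi_l(x)\varphi_l(y)$
converges uniformly to the heat kernel of $B$. This kernel is non-negative,
and its integral over $\tau$ is the Green function $G_B$. In case (b) we
obtain
\[
  \Sigma=\int_BG_B(x,x)\,\sigma^2\,dx\le\frac r2\int_B\sigma^2\,dx ,
\]
so \eqref{eq:noise} holds with $\alpha=\frac12$. In case (c) we use
$2|\sigma(x)\sigma(y)|\le\sigma(x)^2+\sigma(y)^2$ and find
\[
  \Sigma\le\sup_{x\in B}\int_BG_B(x,y)\,|x-y|^{-a}\,dy\;\int_B\sigma^2\,dx
  \le cr^{2-a}\int_B\sigma^2\,dx .
\]
Here we used that $G_B(x,y)$ is bounded by $cr$ if $n=1$, by
$c\log\frac{4r}{|x-y|}$ if $n=2$, and by $c|x-y|^{2-n}$ if $n\ge3$. So
\eqref{eq:noise} holds with $\alpha=1-\frac a2$. In all three cases
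Theorem~\ref{thm:pme} applies.
\end{proof}

Case (b) is the setting of \cite{DGG}. The restrictions $n=1$ in (b) and
$a<2$ in (c) are those under which the linear stochastic heat equation has
function-valued solutions \cite{Dal}.

\begin{thebibliography}{99}

\bibitem{And} D. Andreucci, \emph{$L^\infty_{\rm loc}$-estimates for local
solutions of degenerate parabolic equations}, SIAM J. Math. Anal. 22 (1991).

\bibitem{BDR} V. Barbu, G. Da Prato, M. R\"ockner, \emph{Stochastic porous
media equations}, Lecture Notes in Math. 2163, Springer, 2016.

\bibitem{BR} V. Barbu, M. R\"ockner, \emph{On a random scaled porous media
equation}, J. Differential Equations 251 (2011).

\bibitem{Br} D. Breit, \emph{Regularity theory for nonlinear systems of
SPDEs}, Manuscripta Math. 146 (2015).

\bibitem{BGW} S. Bruno, B. Gess, H. Weber, \emph{Optimal regularity in time
and space for stochastic porous medium equations}, Ann. Probab. 50 (2022).

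\bibitem{Dal} R. C. Dalang, \emph{Extending the martingale measure
stochastic integral with applications to spatially homogeneous s.p.d.e.'s},
Electron. J. Probab. 4 (1999).

\bibitem{DGG} K. Dareiotis, M. Gerencs\'er, B. Gess, \emph{Porous media
equations with multiplicative space-time white noise}, Ann. Inst. Henri
Poincar\'e Probab. Stat. 57 (2021).

\bibitem{DG} K. Dareiotis, B. Gess, \emph{Supremum estimates for degenerate,
quasilinear stochastic partial differential equations}, Ann. Inst. Henri
Poincar\'e Probab. Stat. 55 (2019).

\bibitem{DDH} A. Debussche, S. de Moor, M. Hofmanov\'a, \emph{A regularity
result for quasilinear stochastic partial differential equations of
parabolic type}, SIAM J. Math. Anal. 47 (2015).

\bibitem{DiB} E. DiBenedetto, \emph{Degenerate parabolic equations},
Springer, 1993.

\bibitem{DF} E. DiBenedetto, A. Friedman, \emph{H\"older estimates for
nonlinear degenerate parabolic systems}, J. Reine Angew. Math. 357 (1985).

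\bibitem{DE} L. Diening, F. Ettwein, \emph{Fractional estimates for
non-differentiable elliptic systems with general growth}, Forum Math. 20
(2008).

\bibitem{DKS1} L. Diening, P. Kaplick\'y, S. Schwarzacher, \emph{BMO
estimates for the $p$-Laplacian}, Nonlinear Anal. 75 (2012).

\bibitem{DKS2} L. Diening, P. Kaplick\'y, S. Schwarzacher, \emph{Campanato
estimates for the generalized Stokes system}, Ann. Mat. Pura Appl. 193
(2014).

\bibitem{DL} K. Du, J. Liu, \emph{On the Cauchy problem for stochastic
parabolic equations in H\"older spaces}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Ge1} B. Gess, \emph{Strong solutions for stochastic partial
differential equations of gradient type}, J. Funct. Anal. 263 (2012).

\bibitem{Ge2} B. Gess, \emph{Random attractors for stochastic porous media
equations perturbed by space-time linear multiplicative noise}, Ann. Probab.
42 (2014).

\bibitem{HWW} E. P. Hsu, Y. Wang, Z. Wang, \emph{Stochastic De Giorgi
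iteration and regularity of stochastic partial differential equations}, Ann.
Probab. 45 (2017).

\bibitem{JMZ} B. Jessen, J. Marcinkiewicz, A. Zygmund, \emph{Note on the
differentiability of multiple integrals}, Fund. Math. 25 (1935).

\bibitem{KR} N. V. Krylov, B. L. Rozovskii, \emph{Stochastic evolution
equations}, J. Soviet Math. 16 (1981).

\bibitem{KM} T. Kuusi, G. Mingione, \emph{New perturbation methods for
nonlinear parabolic problems}, J. Math. Pures Appl. 98 (2012).

\bibitem{Liao} N. Liao, \emph{A unified approach to the H\"older regularity
of solutions to degenerate and singular parabolic equations}, J.
Differential Equations 268 (2020).

\bibitem{LR} W. Liu, M. R\"ockner, \emph{Stochastic partial differential
equations: an introduction}, Springer, 2015.

\bibitem{Mik} R. Mikulevicius, \emph{On the Cauchy problem for parabolic
SPDEs in H\"older classes}, Ann. Probab. 28 (2000).

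\bibitem{Mis} M. Misawa, \emph{Local H\"older regularity of gradients for
evolutional $p$-Laplacian systems}, Ann. Mat. Pura Appl. 181 (2002).

\bibitem{OW1} F. Otto, H. Weber, \emph{H\"older regularity for a non-linear
parabolic equation driven by space-time white noise}, preprint, 2015.

\bibitem{OW2} F. Otto, H. Weber, \emph{Quasi-linear SPDEs in divergence
form}, Stoch. Partial Differ. Equ. Anal. Comput. 7 (2019).

\bibitem{Schl} W. Schlag, \emph{Schauder and $L^p$ estimates for parabolic
systems via Campanato spaces}, Comm. Partial Differential Equations 21
(1996).

\bibitem{Schw} S. Schwarzacher, \emph{H\"older--Zygmund estimates for
degenerate parabolic systems}, J. Differential Equations 256 (2014).

\bibitem{Vaz} J. L. V\'azquez, \emph{The porous medium equation.
Mathematical theory}, Oxford University Press, 2007.

\bibitem{Wi} J. Wichmann, \emph{On temporal regularity of strong solutions
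to stochastic $p$-Laplace systems}, SIAM J. Math. Anal. 55 (2023).

\end{thebibliography}

\end{document}
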